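# Identifiability of fixed effects models with binary responses

Claude

*Autonomous unpublished manuscript*

**Abstract.** Binary response models with an unrestricted subject effect are standard in panel data analysis and in educational measurement. With two periods, Chamberlain showed that only the logistic link identifies the common parameters from bounded covariates. Davezies, D'Haultfœuille and Mugnier found further links that work in longer panels and asked whether there are any others. We answer this question for real analytic links. Some finite number of periods gives identifiability and positive information exactly when the link is a rational function along a one-parameter subgroup of a commutative algebraic group. Among non-oscillating links these are the ratios of real exponential polynomials, and the subject effects may then be arbitrary. For oscillating links our sufficiency result assumes that the true effects are bounded. All finite mixtures of logistic distributions belong to the class, while the probit, complementary log-log and Student links have zero information for every number of periods. The proof carries the shifted marginal matrix of restricted latent class models over to a continuum of latent classes.

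## 1. Introduction

Repeated binary responses from one subject are often modeled by adding a subject effect to a linear index and applying a known distribution function $F$, called the link. In the fixed effects approach, nothing is assumed about the distribution of this effect given the covariates. Each subject is observed for only $J$ periods, so the effects cannot be estimated consistently (Neyman and Scott, 1948). The first question is then whether the common parameters are determined by the distribution of the data at all.

For the logistic link they are, because the total score is sufficient for the subject effect (Rasch, 1960). Chamberlain (2010) proved two converses for $J=2$. For any other link, identifiability with bounded covariates fails on an open set of parameters, and the information bound is zero.

These converses do not extend to longer panels. Johnson (2004) and Davezies, D'Haultfœuille and Mugnier (2023) obtained moment conditions free of the subject effect when $F/(1-F)$, or its reciprocal, is a positive combination of $J-1$ exponentials. The latter authors derived identification results from these conditions. They left open whether their family is the only one that permits point identification.

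Functional differencing (Bonhomme, 2012) finds moment conditions when they exist, but does not say for which links they do. For the probit link, the literature has turned to bounds and approximate moment conditions (Chernozhukov et al., 2013; Dhaene and Weidner, 2023). To our knowledge, no characterization is available beyond $J=2$.

Our approach comes from latent class analysis. Xu (2017) arranged the marginal probabilities of a restricted latent class model in a $T$-matrix and observed that shifting the item parameters by constants is an invertible row operation. Suitable shifts remove chosen latent classes, and disjoint blocks of items can do so independently. The same matrix appears in Chen and Moitra (2019), and as the Hadamard extension in Gordon et al. (2024). A fixed effects model has a continuum of latent classes, which cannot be removed one at a time. However, for a monotone link a shifted row changes sign at the class that it removes. We use this to reduce the continuum to finitely many classes.

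The paper makes three contributions.

i) We determine all analytic links that admit a moment condition for some $J$. For every other analytic link, both of Chamberlain's negative conclusions hold for all $J$.

ii) We show that moment conditions always lead to point identification and positive information once enough periods are added. This answers the question of Davezies, D'Haultfœuille and Mugnier in the negative and supplies the full list of analytic links.

iii) We show that the probit model has zero information for every $J$. It is nevertheless point identified from six periods if some subjects have nearly constant indices.

Section 2 describes the model and gives examples. The results are stated in Section 3 and proved in Section 4.

## 2. Models and Applications

### 2.1. Model setup

A subject has covariates $X=(X_1,\dots,X_J)$ with $X_j\in\mathbb R^d$, an unobserved effect $\alpha\in\mathbb R$, and responses $Y\in\{0,1\}^J$. Given $X=x$ and $\alpha$, the responses are independent, with

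$$P(Y_j=1\mid x,\alpha)=F(z_j+\alpha),\qquad z_j=x_j^\top\beta+\lambda_j. \tag{2.1}$$

The link $F$ is known. The common parameter is $\theta=(\beta,\lambda)$, where the period effects are normalized by $\lambda_1=0$. The conditional law $G_x$ of $\alpha$ given $X=x$ is unknown and unrestricted. We write $G=(G_x)$, and $P_{\theta,G}$ for the law of $(X,Y)$. The law of $X$ is held fixed.

The index vectors under $\theta$ and $\bar\theta$ are denoted by $z$ and $\bar z$. For a set $A$ of periods, $z_A$ is the corresponding subvector. We write $\mathbf e_j$ for a standard basis vector and $\mathbf 1$ for the vector of ones.

### 2.2. Examples and Applications

In econometrics, (2.1) describes repeated decisions such as labor force participation. In psychometrics the periods are test items, $\alpha$ is an ability, and $-\lambda_j$ is an item difficulty.

A *real exponential polynomial* is a finite linear combination of functions $u^ke^{\omega u}$ with integers $k\ge0$ and $\omega\in\mathbb R$. We call $F$ *exponential-rational* if it is a ratio of two real exponential polynomials.

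**Example 1 (Logistic and generalized logistic links).** Suppose that $F/(1-F)$ or $(1-F)/F$ is a finite sum of real exponentials. Then $F$ is exponential-rational. This covers the Rasch model and the family of Davezies, D'Haultfœuille and Mugnier (2023).

**Example 2 (Logistic mixtures).** Every finite mixture of logistic distribution functions, with any locations and scales, is exponential-rational. For instance, the equal mixture of two unit-scale logistic laws centered at $\pm a\ne0$ has

$$\frac{F(u)}{1-F(u)}=\frac{e^u(2e^u+s)}{se^u+2},\qquad s=e^a+e^{-a}>2.$$

This function and its reciprocal both have complex poles. Hence $F$ is not covered by Example 1, whatever the number of exponentials.

**Example 3 (Probit, extreme value and Student links).** None of these is exponential-rational. Each tail of an exponential-rational link is asymptotic to $c|u|^ke^{\omega u}$ for some integer $k$, which excludes the probit, log-log and complementary log-log links.

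An exponential-rational link also extends meromorphically to $\mathbb C$. The Student density is proportional to $(\nu+u^2)^{-(\nu+1)/2}$ and is meromorphic only when $\nu$ is an odd integer. In that case its residue at $i\sqrt\nu$ is $1/(2\pi i)$, so it has no meromorphic primitive.

## 3. Main results

### 3.1. Identifiability and the marginal $T$-matrix

**Definition 1.** A value $\bar\theta$ is *observationally equivalent* to $(\theta,G)$ if $P_{\bar\theta,\bar G}=P_{\theta,G}$ for some $\bar G$. The parameter is *identifiable at* $(\theta,G)$ if this forces $\bar\theta=\theta$.

The competing pair $(\bar\theta,\bar G)$ is never restricted in this paper.

Let $H^2(P,\bar P)=E\sum_y\{P(y\mid X)^{1/2}-\bar P(y\mid X)^{1/2}\}^2$ be the squared Hellinger distance. For a direction $h=(\dot\beta,\dot\lambda)$ with $\dot\lambda_1=0$, define the *information*

$$\mathcal I(h)=\liminf_{\varepsilon\to0}\ \varepsilon^{-2}\inf_{\bar G}H^2(P_{\theta+\varepsilon h,\bar G},P_{\theta,G}).$$

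Every submodel $(\theta+\varepsilon h,G_\varepsilon)$ that is differentiable in quadratic mean has Fisher information at least $4\mathcal I(h)$. If $\mathcal I(h)=0$ for some $h\neq0$, Le Cam's two-point argument shows that no estimator based on $N$ subjects is $\sqrt N$-consistent uniformly near $P_{\theta,G}$.

**Marginal $T$-matrix.** Following Xu (2017), let $T(z)$ have rows indexed by $r\in\{0,1\}^J$, columns indexed by the latent classes $\alpha\in\mathbb R$, and entries

$$t_r(z,\alpha)=\prod_{j:\,r_j=1}F(z_j+\alpha).$$

Write $t(z,\alpha)$ for column $\alpha$. The vector $\int t(z,\alpha)\,G_x(d\alpha)$ and the law of $Y$ given $X=x$ determine each other.

A statistic $m(Y)$ is a unique multilinear polynomial in $Y$, which we identify with its coefficient vector. Its conditional mean is

$$m[z](\alpha)=m\big(F(z_1+\alpha),\dots,F(z_J+\alpha)\big)=m^\top t(z,\alpha).$$

If $m_1$ and $m_2$ involve disjoint sets of periods, then

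$$(m_1m_2)[z]=m_1[z]\,m_2[z]. \tag{3.1}$$

The left null space of $T(z)$ is

$$\mathcal N(z)=\{m:\ m[z](\alpha)=0\text{ for all }\alpha\}.$$

Its nonzero elements are the moment conditions that hold for every $G_x$. Note that $\mathcal N(z+a\mathbf 1)=\mathcal N(z)$ for all real $a$.

### 3.2. Identifiability results

We use the following conditions.

**(C1)** $F$ is a real analytic distribution function on $\mathbb R$ with bounded derivative.

**(C2)** $X$ is bounded and has a Lebesgue density on $\mathbb R^{dJ}$.

**(C3)** There are a nondegenerate compact interval $I$ and $\kappa>0$ such that $G_x(d\alpha)\ge\kappa\,d\alpha$ on $I$ for all $x$.

**(C4)** $F$ is non-oscillating: every polynomial in finitely many translates of $F$ either vanishes identically or has finitely many real zeros.

**Remark 1.** Under C1, $F$ is strictly increasing and $0<F<1$. Condition C4 holds for every Pfaffian function on $\mathbb R$ (Khovanskii, 1991), and hence for all the links of Section 2.2. Condition C3 is not needed for the positive identifiability statements of Theorems 1 and 2.

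**Definition 2.** A link $F$ is of *group type* if there exist

- a connected commutative algebraic group $\mathbb G$ over $\mathbb R$,
- a continuous homomorphism $\gamma:\mathbb R\to\mathbb G(\mathbb R)$ with Zariski dense image, and
- a rational function $\rho$ on $\mathbb G$,

such that $F(u)=\rho(\gamma(u))$ wherever the right side is defined.

Exponential-rational links arise from $\gamma(u)=(u,e^{\omega_1u},\dots,e^{\omega_ku})$, with $\mathbb G$ the Zariski closure of the image. The link with odds $e^u(2+\sin u)$ is of group type but violates C4.

We first determine when moment conditions exist.

**Proposition 1.** *Assume C1. If $F$ is of group type, then for some $J$ we have $\mathcal N(z)\ne\{0\}$ for all $z\in\mathbb R^J$. Otherwise, for every $J$, the set $U_J=\{z\in\mathbb R^J:\mathcal N(z)=\{0\}\}$ is open and its complement has Lebesgue measure zero.*

A moment condition need not identify $\theta$, since a false value may satisfy it under a particular $G$. The main theorem shows that additional periods remove this difficulty.

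**Theorem 1.** *Assume C1.*

*(a) Let $F$ be of group type. For each $M<\infty$ there is $J_0=J_0(F,M)$ with the following property. Suppose that $J\ge J_0$, C2 holds, $\beta\ne0$, and $|\alpha|\le M$ and $\max_j|z_j|\le M$ almost surely. Then the parameter is identifiable at $(\theta,G)$. If C3 also holds, then $\mathcal I(h)>0$ for every $h\ne0$.*

*(b) Suppose that $F$ is not of group type. Let $J\geq2$ be arbitrary, and assume C2 and C3. There is a nonempty open set $\Theta_0$, not depending on $G$, such that for $\theta\in\Theta_0$ every $\bar\theta$ close enough to $\theta$ is observationally equivalent to $(\theta,G)$. Moreover, at every $\theta$ with $\beta\ne0$, we have $\mathcal I(h)=0$ for all $h$.*

For non-oscillating links the class is elementary, and the bound $M$ can be dropped. Suppose that $F=f/g$ is exponential-rational. Choose a space

$$W=\operatorname{span}\{u^ke^{\omega_iu}:\ 0\le k<r_i,\ 1\le i\le p\}$$

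containing $f$ and $g$. Let $W^J$ be the span of all products of $J$ elements of $W$, and put $D_J=\dim W^J$. Since $D_J$ grows polynomially, there is a least $n_1\ge1$ with $D_{n_1}<2^{n_1}$.

**Theorem 2.** *Assume C1 and C4. Then $F$ is of group type if and only if it is exponential-rational. In that case Theorem 1(a) holds with $M=\infty$ and $J_0=2(D_{n_1}-1)$.*

Thus, under C1, C2 and C4, some number of periods gives identifiability for every $G$ and every $\theta$ with $\beta\ne0$ if and only if $F$ is exponential-rational.

For a mixture of $K$ logistic laws with a common scale, we may take $D_J=KJ+1$, so $O(K\log K)$ periods suffice. The two-component link of Example 2 has a moment condition with three periods and is identifiable with twelve. The links of Example 3 fall under Theorem 1(b) for every $J$.

As in Chamberlain's theorem, part (b) asserts nonidentifiability only on an open set. The next result shows that it cannot be asserted everywhere.

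**Proposition 2.** *Let $F=\Phi$ be the probit link, $J\ge6$ and $\beta\ne0$, and assume C2 and C3. Suppose that the density of $X$ is positive near a point $x^0$ at which $z_1=\dots=z_J$. Then the parameter is identifiable at $(\theta,G)$.*

The support condition holds, for example, if $\lambda=0$ and $X$ has a positive density on a cube $[a,b]^{dJ}$. By Theorem 1(b), the information is still zero.

**Remark 2.** Several ingredients have earlier sources. The perturbation argument for Theorem 1(b) follows the idea of Chamberlain (2010); the new input is Proposition 1. That proposition is in the tradition of the addition theorems of Weierstrass and Painlevé (1903), and it uses a theorem of Weil (1955). Matching sign changes is a classical device for Chebyshev systems (Karlin and Studden, 1966). Proposition 2 starts from the sign comparison of Manski (1987), and subjects with nearly constant covariates were used for other purposes by Hoderlein and White (2012).

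**Remark 3.** Our values of $J_0$ are not minimal: Theorem 2 gives four for the logistic link, where two suffice. We do not classify nonanalytic links such as the Laplace link. For oscillating links of group type, we do not know whether $M=\infty$ is allowed.

## 4. Proof of the main results

With $I$ as in C3, or any nondegenerate compact interval when C3 is not assumed, put

$$\Sigma(z)=\int_I t(z,\alpha)\,t(z,\alpha)^\top d\alpha .$$

This matrix is analytic in $z$ and positive semidefinite. Since $m[z]$ is analytic in $\alpha$, we have $\ker\Sigma(z)=\mathcal N(z)$.

An analytic matrix function on a Euclidean space has constant rank outside a closed null set. For positive semidefinite matrices, $\ker\Sigma_1\subset\ker\Sigma_2$ is equivalent to $\operatorname{rank}(\Sigma_1+\Sigma_2)=\operatorname{rank}\Sigma_1$. This gives a zero-one principle.

**(Z)** *If $\Sigma_1$ and $\Sigma_2$ are analytic and positive semidefinite on a Euclidean space, then $\ker\Sigma_1\subset\ker\Sigma_2$ holds either almost everywhere or almost nowhere.*

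### 4.1. Proof of Theorem 1

The proof has five steps. The first three give part (a), and the last two give part (b).

- Step 1: if some $\bar\theta\ne\theta$ is observationally equivalent, then $G_x$ has a bounded number of support points.
- Step 2: such a $G_x$ leads to a contradiction.
- Step 3: the information is positive.
- Step 4: without moment conditions, nearby parameters are observationally equivalent.
- Step 5: without moment conditions, the information is zero.

Let $F$ be of group type. By Proposition 1 there is a least $n$ such that $\mathcal N(z)\ne\{0\}$ for all $z\in\mathbb R^n$. Since $F$ is not constant, $n\ge2$.

Put $\Omega=[-M,M]$. We use the following finiteness theorem of Gabrielov (1968). If $\varphi(w,\alpha)$ is analytic near $B\times\Omega$, where $B$ is a compact box, then the number of connected components of $\{\alpha\in\Omega:\varphi(w,\alpha)=0\}$ is bounded uniformly over $w\in B$. Applying it with $w=(z,m)$ and rescaling $m$, we obtain $L\ge1$ such that

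$$\text{for } z\in\Omega^n,\text{ every function } m[z]\not\equiv0 \text{ has at most } L \text{ zeros in }\Omega. \tag{4.1}$$

We take $J_0=L+\max(n,L)$.

The next lemma says that the null space moves when the parameter moves. It is proved in Section 4.3.

**Lemma 1.** *Let $\beta\neq0$, and let $A$ be a set of $n$ periods.*

*(i) If $\bar\beta\ne\beta$, or $\bar\lambda-\lambda$ is not constant on $A$, then $\mathcal N(\bar z_A)\not\subset\mathcal N(z_A)$ for Lebesgue almost every $x$.*

*(ii) Let $\dot z_j=x_j^\top\dot\beta+\dot\lambda_j$. Suppose that $\dot\beta\ne0$, or $\dot\lambda$ is not constant on $A$. Then for Lebesgue almost every $x$ there is an analytic curve $m_\varepsilon\in\mathcal N(z_A+\varepsilon\dot z_A)$, defined near $\varepsilon=0$, whose derivative at zero satisfies $\dot m\notin\mathcal N(z_A)$.*

**Step 1.** We begin with the shift construction. Fix $x$ with $z\in\Omega^J$, a set $A$ of $n$ periods, and a function $\varphi=m[z_A]\not\equiv0$. Let $a_1,\dots,a_k$ be its zeros of odd multiplicity in $\Omega$. By (4.1), $k\le L$. Choose distinct periods $j_1,\dots,j_k$ outside $A$ and define

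$$\psi(Y)=\prod_{i=1}^k\{Y_{j_i}-F(z_{j_i}+a_i)\}.$$

Then $\psi[z]$ is a row of the shifted $T$-matrix of Xu (2017, Proposition 3). Since $F$ is strictly increasing, $\psi[z](\alpha)$ has the sign of $\prod_i(\alpha-a_i)$. Therefore

$$\varphi\,\psi[z]\ \text{ does not change sign on }\Omega\text{ and vanishes there only at zeros of }\varphi. \tag{4.2}$$

Now suppose that $P_{\bar\theta,\bar G}=P_{\theta,G}$ with $\bar\theta\ne\theta$. Because $n\ge2$ and $\lambda_1=\bar\lambda_1=0$, some $A$ satisfies the hypothesis of Lemma 1(i). By C2 we can fix one $x$ at which the two conditional laws of $Y$ agree, $z\in\Omega^J$, $G_x(\Omega)=1$, and there is a statistic

$$m\in\mathcal N(\bar z_A)\setminus\mathcal N(z_A). \tag{4.3}$$

Construct $\psi$ for $\varphi=m[z_A]$. By (3.1), $m\psi$ has mean zero under $(\bar z,\bar G_x)$. Hence $\int\varphi\,\psi[z]\,dG_x=0$. By (4.2), $G_x$ is concentrated on the zeros of $\varphi$ in $\Omega$, so it has at most $L$ support points.

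**Step 2.** Denote these support points by $\alpha_1,\dots,\alpha_k$, and put $\delta=z-\bar z$. By (4.3), $\delta$ is not a multiple of $\mathbf 1$.

We first show that $\bar G_x$ also has finite support. Since $J\ge2L$, we can assign disjoint pairs of periods to $\alpha_1,\dots,\alpha_k$. For the pair $\{j,j'\}$ assigned to $\alpha_i$, set

$$b_i=\alpha_i+\tfrac12(\delta_j+\delta_{j'}),\qquad q_i(Y)=\{Y_j-F(\bar z_j+b_i)\}\{Y_{j'}-F(\bar z_{j'}+b_i)\}.$$

The function $q_i[\bar z]$ is nonnegative and vanishes only at $b_i$. The two factors of $q_i[z](\alpha_i)$ have the signs of $\delta_j-\delta_{j'}$ and $\delta_{j'}-\delta_j$. Thus $c_i=-q_i[z](\alpha_i)\ge0$.

Consider the statistic $\prod_i(q_i+c_i)$. Under $z$, its conditional mean vanishes at every $\alpha_i$, so its mean is zero. Under $\bar z$, its conditional mean is nonnegative, and it is positive outside $\{b_1,\dots,b_k\}$. Hence $\bar G_x$ is concentrated on that set. Relabel the distinct elements of the set as $b_1,\dots,b_{k'}$.

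We now remove every class except $\alpha_1$. Let

$$S_l=\{j:\ \delta_j\ne b_l-\alpha_1\},\qquad l=1,\dots,k'.$$

Each $S_l$ is nonempty because $\delta$ is not constant. The complements of these sets are pairwise disjoint, so all but at most one of the $S_l$ have at least $J/2\ge L$ elements. Starting with the smallest set, we can therefore choose distinct periods $j_l\in S_l$. Since $k+k'-1\le J$, we can choose further distinct periods $i_2,\dots,i_k$.

The statistic

$$\prod_{l=1}^{k'}\{Y_{j_l}-F(\bar z_{j_l}+b_l)\}\ \prod_{l=2}^{k}\{Y_{i_l}-F(z_{i_l}+\alpha_l)\}$$

has mean zero under $(\bar z,\bar G_x)$. Under $z$, its conditional mean vanishes at $\alpha_2,\dots,\alpha_k$ but not at $\alpha_1$. Its mean under $(z,G_x)$ is therefore nonzero. This contradiction proves identifiability.

**Step 3.** Assume C3 and let $h\ne0$. Choose $A$ as in Lemma 1(ii). For almost every $x$, take $m_\varepsilon$ from that lemma and construct $\psi$ for $\varphi=\dot m[z_A]$. By (4.2) and C3,

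$$b=\int\varphi\,\psi[z]\,dG_x\ne0.$$

The statistic $m_\varepsilon\psi$ is bounded uniformly for small $\varepsilon$. Given $x$, it has mean zero under $(\theta+\varepsilon h,\bar G)$ for every $\bar G$, and mean $\varepsilon b+O(\varepsilon^2)$ under $(\theta,G)$. Thus, for small $\varepsilon$, the $\ell_1$ distance between the two conditional laws is at least $c(x)|\varepsilon|$, where $c(x)>0$ does not depend on $\bar G$. Their squared Hellinger distance is then at least $c(x)^2\varepsilon^2/4$.

Apply Fatou's lemma along a sequence $(\varepsilon_k,\bar G_k)$ that attains $\mathcal I(h)$. This gives $\mathcal I(h)>0$.

**Step 4.** Now suppose that $F$ is not of group type. Let $\Theta_0$ be the set of $\theta$ such that $z\in U_J$ for every $x$ in the compact support of $X$. This set is open. It contains $(0,\lambda)$ whenever $\lambda\in U_J$ and $\lambda_1=0$. Such $\lambda$ exist, because $U_J$ is nonempty and invariant under common shifts.

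Whenever $\bar z\in U_J$, define

$$\Delta_x=\int\{t(z,\alpha)-t(\bar z,\alpha)\}\,G_x(d\alpha),\qquad \zeta_x(\alpha)=1_I(\alpha)\,t(\bar z,\alpha)^\top\Sigma(\bar z)^{-1}\Delta_x,$$

and put

$$\bar G_x(d\alpha)=G_x(d\alpha)+\zeta_x(\alpha)\,d\alpha. \tag{4.4}$$

Then $\int t(\bar z,\alpha)\,d\bar G_x=\int t(z,\alpha)\,dG_x$. The row $r=0$ shows that $\bar G_x$ has total mass one. By C3, it is a probability measure if $\sup_\alpha|\zeta_x(\alpha)|\le\kappa$.

Since $F'$ and $X$ are bounded, $\|\Delta_x\|\le C\|\bar\theta-\theta\|$. For $\theta\in\Theta_0$, the matrix $\Sigma(\bar z)^{-1}$ is bounded uniformly over $x$ in the support and $\bar\theta$ near $\theta$. So (4.4) makes every sufficiently close $\bar\theta$ observationally equivalent to $(\theta,G)$.

**Step 5.** Let $\beta\ne0$ and $\bar\theta=\theta+\varepsilon h$. The vector $z$ has a density, so $z\in U_J$ almost surely. Let $B_\varepsilon$ be the set of $x$ at which $\bar z\notin U_J$ or $\sup_\alpha|\zeta_x(\alpha)|>\kappa$. Almost every $x$ lies outside $B_\varepsilon$ for all small $\varepsilon$, so $P(X\in B_\varepsilon)\to0$.

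Outside $B_\varepsilon$, use (4.4), so that the two conditional laws agree. On $B_\varepsilon$, take $\bar G_x=G_x$. There the conditional cell probabilities differ by $O(\varepsilon)$ uniformly in $x$. They are also bounded away from zero, by C2 and C3. Hence

$$H^2(P_{\bar\theta,\bar G},P_{\theta,G})\le C\varepsilon^2P(X\in B_\varepsilon)=o(\varepsilon^2).\qquad\square$$

### 4.2. Proof of Theorem 2

Let $F=f/g$ be exponential-rational. The space $W$ is invariant under translation. Therefore every row of $T(z)$, multiplied by $\prod_jg(z_j+\alpha)$, lies in $W^J$. For $J=n_1$ the rows must be linearly dependent. By Proposition 1, $F$ is of group type, and $n\le n_1$.

The space $W^{n_1}$ has the same form as $W$. A nonzero element of a $D$-dimensional space of this form has at most $D-1$ real zeros (Pólya and Szegő, 1976, Part V, Problem 75). A statistic of $n$ periods is also a statistic of $n_1$ periods, so (4.1) holds with $\Omega=\mathbb R$ and $L=D_{n_1}-1$.

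The functions $f^ig^{n_1-i}$, $0\le i\le n_1$, are linearly independent, which gives $L\ge n_1\ge n$. Steps 1–3 used the finiteness of $M$ only to obtain (4.1). They therefore apply with $M=\infty$ and $J_0=2L$.

Conversely, let $F$ be of group type and satisfy C4. Let $\mathbb K$ be the field generated over $\mathbb R$ by the translates of $F$. The proof of Proposition 1 shows that $\mathbb G$ and $\gamma$ can be chosen so that composition with $\gamma$ identifies $\mathbb R(\mathbb G)$ with $\mathbb K$. By C4, each nonzero element of $\mathbb K$ has finitely many zeros.

Chevalley's theorem states that a connected algebraic group over a perfect field maps onto an abelian variety with connected affine kernel (see Conrad, 2002). Let $\mathbb A$ be this quotient of $\mathbb G$, and let $\bar\gamma:\mathbb R\to\mathbb A(\mathbb R)$ be the induced homomorphism.

Suppose that $\dim\mathbb A>0$. Take a nonconstant rational function on $\mathbb A$ that is regular at the identity, and let $\phi\in\mathbb K$ be its composition with $\bar\gamma$. Then $\phi$ is analytic and nonconstant on some interval $[-\epsilon,\epsilon]$. Since $\mathbb A(\mathbb R)$ is compact, there are $\tau_k\to\infty$ such that $\bar\gamma(\tau_k)$ tends to the identity. Hence $\phi(\tau_k+\cdot)\to\phi$ uniformly on $[-\epsilon,\epsilon]$. If $c$ lies strictly between two values of $\phi$ on that interval, then $\phi-c$ has infinitely many zeros. This contradicts C4.

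Thus $\mathbb G$ is affine, and so it is a closed subgroup of a general linear group over $\mathbb R$. Then $\gamma(u)=e^{uB}$ for a real matrix $B$, and the entries of $e^{uB}$ generate $\mathbb K$. If $B$ had an eigenvalue $a+ib$ with $b\ne0$, then $e^{au}\sin bu$ would be a real linear combination of these entries, again contradicting C4. The entries are therefore real exponential polynomials, and $F\in\mathbb K$ is exponential-rational. $\square$

### 4.3. Proofs of Propositions 1–2 and Lemma 1

**Proof of Proposition 1.** For each $J$, the analytic function $\det\Sigma(z)$ vanishes either identically or on a closed null set. It remains to show that it vanishes identically for some $J$ if and only if $F$ is of group type.

*Sufficiency.* Let $F=\rho\circ\gamma$. Choose an affine open subset of $\mathbb G$, with coordinate functions $\xi=(\xi_1,\dots,\xi_k)$, that contains $\gamma(O)$ for some open interval $O$. Since $\gamma$ is analytic, $\gamma(O)$ is Zariski dense.

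The composition of $\rho$ with the group law is a rational function on $\mathbb G\times\mathbb G$. Hence

$$Q(s,\alpha)\,F(s+\alpha)=P(s,\alpha),\qquad s,\alpha\in O,$$

where $P$ and $Q$ are polynomials, of degree at most $e$ say, in $\xi(\gamma(s))$ and $\xi(\gamma(\alpha))$. Zariski density gives $Q\not\equiv0$.

For almost every $z\in O^J$, the function $\prod_jQ(z_j,\alpha)$ is not identically zero in $\alpha$. After multiplication by it, each row of $T(z)$ is, on $O$, a polynomial of degree at most $eJ$ in $\xi(\gamma(\alpha))$. If $2^J>(eJ+1)^k$, the rows are linearly dependent on $O$, and hence on $\mathbb R$. Thus $\det\Sigma\equiv0$.

*Necessity.* Let $n\ge2$ be the least number of periods with $\det\Sigma\equiv0$. Fix $w\in\mathbb R^{n-1}$ with $\mathcal N(w)=\{0\}$. Write $F_a(u)=F(a+u)$, and put $v_S=\prod_{j\in S}F_{w_j}$ for $S\subset\{1,\dots,n-1\}$. The functions $v_S$ are linearly independent.

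For every $a$, a nonzero element of $\mathcal N(w,a)$ gives a relation $QF_a=P$, where $P$ and $Q$ lie in the span of the $v_S$. Their independence forces $Q\not\equiv0$. Therefore the field $\mathbb K$ generated by all translates of $F$ is the fraction field of the finitely generated algebra

$$R=\mathbb R[F_{w_1},\dots,F_{w_{n-1}}].$$

We need the following observation. Let $f_1,\dots,f_p$ be analytic on $\mathbb R^2$. Suppose that $f_i(\cdot,u)\in\mathbb K$ for each $u$, and that the functions $f_i(s,\cdot)$ are linearly dependent for each $s$. Then

$$\sum_ic_i(s)f_i(s,u)=0\quad\text{for some }c_i\in\mathbb K,\text{ not all zero}. \tag{4.5}$$

Indeed, every determinant $\det\{f_i(s,u_l)\}_{i,l\le p}$ vanishes for all $s$. So the vectors $(f_i(\cdot,u))_{i\le p}$, $u\in\mathbb R$, lie in a common hyperplane of $\mathbb K^p$.

Let $\mathbb K_s$, $\mathbb K_u$ and $\mathbb K_{s+u}$ be the copies of $\mathbb K$ with the indicated arguments, inside the fraction field of the analytic functions on $\mathbb R^2$. We apply (4.5) to two families, each of which consists, for fixed $s$, of the rows of a $T$-matrix with $n$ periods.

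- The family $\{v_S(u),\ v_S(u)F_a(s+u)\}_S$ gives $F_a(s+u)\in\mathbb K_s\mathbb K_u$.
- The family $\{v_S(s+u),\ v_S(s+u)F_a(u)\}_S$ gives $F_a(u)\in\mathbb K_s\mathbb K_{s+u}$.

In both cases the coefficient of $F_a$ in (4.5) is nonzero, by the independence of the $v_S$. Using also the symmetry between $s$ and $u$, we obtain

$$\mathbb K_s\mathbb K_u=\mathbb K_s\mathbb K_{s+u}=\mathbb K_{s+u}\mathbb K_u. \tag{4.6}$$

Let $V$ be the affine variety over $\mathbb R$ with coordinate ring $R$. It is geometrically integral, since $R\otimes\mathbb C$ is a ring of complex-valued analytic functions on $\mathbb R$. The ring $R^{\otimes k}$ embeds in the analytic functions on $\mathbb R^k$. In particular, $\mathbb R(V\times V)=\mathbb K_s\mathbb K_u$.

The embedding $\phi\mapsto\phi(s+u)$ of $\mathbb K$ therefore defines a dominant rational map $\mu:V\times V\dashrightarrow V$. It is commutative and associative, because addition on $\mathbb R$ is. By (4.6), the maps

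$$(\xi,\eta)\mapsto(\xi,\mu(\xi,\eta)),\qquad(\xi,\eta)\mapsto(\mu(\xi,\eta),\eta)$$

are birational.

We now use the theorem of Weil (1955); see also Bosch, Lütkebohmert and Raynaud (1990, Section 5.1). It states that a geometrically integral variety carrying an associative rational law, for which these two maps are birational, is birational over the ground field to a connected algebraic group, with the given law becoming the group law. We obtain a commutative group $\mathbb G$ over $\mathbb R$ with $\mathbb R(\mathbb G)=\mathbb K$.

It remains to construct $\gamma$. The analytic curve $u\mapsto(F_{w_j}(u))_j$ is Zariski dense in $V$, so it meets any proper closed subset only at a discrete set of values of $u$. It thus induces an analytic map $\gamma_0:\mathbb R\setminus E\to\mathbb G(\mathbb R)$, where $E$ is closed and discrete. The identity $\gamma_0(s+u)=\gamma_0(s)\gamma_0(u)$ holds on a dense subset of $\mathbb R^2$. By continuity it holds whenever $s,u,s+u\notin E$.

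Define $\gamma(u)=\gamma_0(u+s)\gamma_0(s)^{-1}$ for any $s$ with $s,u+s\notin E$. For fixed $s$, this expression is continuous near $u$ and agrees with $\gamma_0$ off $E$. So it does not depend on $s$, and it is a continuous extension of $\gamma_0$. By continuity it is a homomorphism. Its image is Zariski dense, and composition with $\gamma$ is the identification $\mathbb R(\mathbb G)=\mathbb K$. Since $F\in\mathbb K$, the link is of group type. $\square$

**Proof of Proposition 2.** Let $P_{\bar\theta,\bar G}=P_{\theta,G}$. For almost every $x$ near $x^0$, the mean of $Y_i-Y_j$ has the sign of $z_i-z_j$, and also that of $\bar z_i-\bar z_j$. For $i\neq j$, the first of these affine functions of $x$ is nonconstant and vanishes at $x^0$. The second is therefore a positive multiple of the first. Comparing the coefficients of $x_i$ gives one constant $c>0$ such that

$$\bar\beta=c\beta,\qquad \bar z_i-\bar z_j=c(z_i-z_j)\quad\text{for all }i,j.$$

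It suffices to prove that $c=1$.

Let $x\to x^0$ through points at which the two conditional laws agree and the $z_j$ are distinct. For a set $S$ of $k+1\le4$ periods, define the divided difference statistic

$$d_S(Y)=k!\sum_{j\in S}\frac{Y_j}{\prod_{i\in S\setminus\{j\}}(z_j-z_i)}.$$

The derivatives of $\Phi$ are bounded. By the mean value theorem for divided differences, uniformly in $\alpha$,

$$d_S[z](\alpha)=\Phi^{(k)}(z_1+\alpha)+o(1),\qquad d_S[\bar z](\alpha)=c^k\Phi^{(k)}(\bar z_1+\alpha)+o(1).$$

Put

$$V_1=d_{\{1,2,3\}}d_{\{4,5,6\}}-d_{\{1,2,3,4\}}d_{\{5,6\}},\qquad V_2=d_{\{1,2\}}d_{\{3,4\}}.$$

The probit link satisfies $(\Phi'')^2-\Phi'''\Phi'=(\Phi')^2$. By (3.1), the two parameter values give, respectively,

$$E(V_1\mid x)=E(V_2\mid x)+o(1),\qquad E(V_1\mid x)=c^2E(V_2\mid x)+o(1).$$

By C3, $E(V_2\mid x)\ge\kappa\int_I\Phi'(z_1+\alpha)^2d\alpha+o(1)$, which stays away from zero. Hence $c=1$. $\square$

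**Proof of Lemma 1.** We drop the subscript $A$. By the choice of $n$, we have $\mathcal N(z)\neq\{0\}$ for all $z\in\mathbb R^n$, and $\mathcal N(w)=\{0\}$ for almost every $w\in\mathbb R^{n-1}$.

Suppose that $\mathcal N(w)=\{0\}$, $m_k\in\mathcal N(w,s_k)$ and $m_k\to m$. Passing to the limit at each fixed $\alpha$ gives

$$m(\cdot,1)=0\ \text{ if } s_k\to+\infty,\qquad m(\cdot,0)=0\ \text{ if } s_k\to-\infty. \tag{4.7}$$

A multilinear polynomial satisfying both conclusions is zero.

*The symmetries of $\mathcal N$.* Let $\Gamma$ be the group of maps $z\mapsto cz+\delta$, with $c\ne0$ and $\delta\in\mathbb R^n$, such that $\mathcal N(cz+\delta)=\mathcal N(z)$ for almost every $z$. It contains the common shifts $z\mapsto z+a\mathbf 1$, and it is normalized by permutations of the coordinates. We claim that it consists only of the common shifts.

First suppose that $\Gamma$ contains a translation by a nonconstant vector $\delta$. Subtracting a copy of $\delta$ with two unequal entries exchanged gives a translation by $a(\mathbf e_i-\mathbf e_j)$ with $a\ne0$. Permuting, summing and adding a common shift gives a translation by $na\,\mathbf e_n$. Then, for almost every $z$, we have $\mathcal N(z+kna\,\mathbf e_n)=\mathcal N(z)$ for all integers $k$. Letting $k\to\pm\infty$ in (4.7) gives $\mathcal N(z)=\{0\}$, a contradiction.

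Now let $z\mapsto cz+\delta$ be any element of $\Gamma$. For each permutation $\pi$, the translation by $\pi\delta-\delta$ lies in $\Gamma$. This vector is therefore constant, and its entries sum to zero. So $\delta$ is constant, and $z\mapsto cz$ lies in $\Gamma$.

Suppose that $c<0$. By Fubini's theorem, there is $w$ with $\mathcal N(w)=\mathcal N(cw)=\{0\}$ and $\mathcal N(w,s)=\mathcal N(cw,cs)$ for almost every $s$. Take such values $s_k\to+\infty$, and unit vectors $m_k\in\mathcal N(w,s_k)$ that converge to some $m$. Both conclusions of (4.7) hold, which contradicts $\|m\|=1$.

Suppose that $c>0$ and $c\ne1$. After inverting if necessary, $c>1$. Fix $y\in\{0,1\}^n$, and consider the open orthant in which $z_j>0$ exactly when $y_j=1$. For almost every $z$ in this orthant and every $m\in\mathcal N(z)$,

$$0=m[c^kz](0)\to m(y)\qquad\text{as }k\to\infty.$$

Let $v$ be the vector with $m(y)=m^\top v$. Principle (Z), with $\Sigma_1=\Sigma$ and $\Sigma_2=vv^\top$, shows that for almost every $z\in\mathbb R^n$ all elements of $\mathcal N(z)$ vanish at $y$. Since this holds for each $y$, we get $\mathcal N(z)=\{0\}$ almost everywhere. This contradiction proves the claim.

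*Part (i).* If the conclusion fails, then (Z) gives $\mathcal N(\bar z)\subset\mathcal N(z)$ for almost every $x$.

If $\bar\beta$ is not a multiple of $\beta$, the affine map $x\mapsto(z,\bar z)$ is onto $\mathbb R^{2n}$. If $\bar\beta=0$, then $\bar z$ does not depend on $x$. In either case, one fixed nonzero $m$ belongs to $\mathcal N(z)$ for almost every $z$. The polynomial $m$ then vanishes on $(0,1)^n$, which is impossible.

So $\bar\beta=c\beta$ with $c\ne0$, and $\bar z=cz+(\bar\lambda-c\lambda)$. The spaces $\mathcal N(\bar z)$ and $\mathcal N(z)$ have the same dimension almost everywhere, so this map belongs to $\Gamma$. By the claim, $c=1$ and $\bar\lambda-\lambda$ is constant on $A$, contrary to the hypothesis.

*Part (ii).* Let $k$ be the minimum of $\dim\mathcal N(z)$, and write $\det\{\Sigma(z)+\tau\,\mathrm{Id}\}=\tau^k\chi(z,\tau)$. Here $\chi$ is a polynomial in $\tau$ with coefficients analytic in $z$. The set $U=\{z:\chi(z,0)\ne0\}$ is open and has full measure. On $U$, the orthogonal projector onto $\mathcal N(z)$ is

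$$\Pi(z)=\chi(z,-\Sigma(z))/\chi(z,0).$$

The derivative $\dot\Pi$ of $\Pi$ at $z$ in the direction $\dot z$ is thus a ratio of analytic functions of $x$. It vanishes either identically or only on a null set.

Suppose that it vanishes identically. If $\dot\beta$ is not a multiple of $\beta$, then $x\mapsto(z,\dot z)$ is onto, so all directional derivatives of $\Pi$ vanish. If $\dot\beta=c\beta$, then $\dot z=cz+(\dot\lambda-c\lambda)$. In either case, $\Pi$ has zero derivative along some vector field $z\mapsto cz+\delta$ that is not a constant multiple of $\mathbf 1$.

Let $g_\tau$ be the flow of this field. For $z\in U$, the function $\tau\mapsto\Pi(g_\tau z)$ is a ratio of analytic functions on $\mathbb R$ with zero derivative, so it is constant. Hence $g_\tau\in\Gamma$ for all $\tau$, which contradicts the claim.

Thus $\dot\Pi\ne0$ for almost every $x$. Differentiating $\Pi^2=\Pi$ gives $\dot\Pi=\dot\Pi\Pi+(\dot\Pi\Pi)^\top$ and $\Pi\dot\Pi\Pi=0$. The first identity shows that $\dot\Pi m\ne0$ for some $m\in\mathcal N(z)$. The second shows that $\dot\Pi m$ is orthogonal to $\mathcal N(z)$. The curve $m_\varepsilon=\Pi(z+\varepsilon\dot z)m$ has the required properties. $\square$
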